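# The minimax rate for one coefficient in sparse linear regression with unknown design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $k$-sparse Gaussian linear regression with $n$ observations, $p$ covariates and an unknown, well-conditioned design covariance. The debiased Lasso estimates one coefficient at the rate $n^{-1/2}+k\log(p)/n$. This rate is known to be optimal when $k\le p^{\gamma}$ with $\gamma<1/2$. For larger $k$ the known bounds differ by a polynomial factor. We prove that, for $p\ge n^{1+\delta}$ and $k\le n/\log^{10}p$, the minimax rate for estimation and for confidence intervals is
$$\frac1{\sqrt n}+\frac kn\log\Big(e+\frac p{k^2}\Big).$$
Both the lower bound and the upper bound are new. The proofs build on the Fourier and moment-matching method that Carpentier and Verzelen developed for sparsity testing.

## 1. Introduction

We observe $n$ independent copies of $(X,Y)$, where
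$$Y=X^\top\beta+\sigma\varepsilon,\qquad X\sim N(0,\Sigma)\text{ in }\mathbb R^p,$$
and $\varepsilon\sim N(0,1)$ is independent of $X$. Fix $M>1$ and put
$$\mathcal U=\{\Sigma: M^{-1}I\preceq\Sigma\preceq MI\},\qquad \Theta(k)=\{(\beta,\Sigma,\sigma):\|\beta\|_0\le k,\ \Sigma\in\mathcal U,\ 0<\sigma\le1\}.$$

Fix $\alpha\in(0,1/2)$. Let $\mathcal L^*$ be the minimax expected length of intervals that cover $\beta_1$ with probability at least $1-\alpha$ throughout $\Theta(k)$. Let $\mathcal R^*$ be the infimum of the $\rho$ for which some estimator is within $\rho$ of $\beta_1$ with probability at least $1-\alpha$ throughout $\Theta(k)$. Clearly $\mathcal L^*\le2\mathcal R^*$.

### Previous results

The debiased Lasso was introduced by Zhang and Zhang [18], van de Geer et al. [15], and Javanmard and Montanari [6]. Cai and Guo [2, Theorem 1] proved that
$$\mathcal L^*\asymp \frac1{\sqrt n}+\frac{k\log p}n\qquad\text{if } k\le c\min\Big(p^\gamma,\frac n{\log p}\Big)\text{ for a fixed }\gamma<\tfrac12. \tag{1}$$
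The condition $k\lesssim p^\gamma$ remains in the later optimality theory of Javanmard and Montanari [7] and of Xie and Huang [17]. Formula (1) is nevertheless sometimes quoted for all $k\lesssim n/\log p$; see [3, §2.2.1].

When $p\ll n^2$, the condition excludes the range $\sqrt p\le k\ll n/\log p$. The upper bound in (1) still holds there, but the lower bound gives only $p^{1/2-o(1)}/n$. For example, if $p=n^{1.2}$ and $k=n^{0.9}$, these bounds are $n^{-0.4-o(1)}$ and $n^{-0.1}\log n$.

Results for dense $\beta$ do not cover this range. They include lower bounds for the explained variance [10, 16] and Lu's recent minimax rate for linear functionals when $p\asymp n$ [12].

### New results

**Theorem 1.** Fix $M>1$, $\delta>0$ and $\alpha\in(0,1/2)$. There are $c,C,n_0>0$ such that, whenever $n\ge n_0$, $p\ge n^{1+\delta}$ and $1\le k\le n/\log^{10}p$,
$$c\Psi\le\mathcal L^*\le2\mathcal R^*\le C\Psi,\qquad \Psi=\frac1{\sqrt n}+\frac kn\log\Big(e+\frac p{k^2}\Big).$$
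The upper bound also holds for $\xi^\top\beta$, for every unit vector $\xi$. The lower bound holds for $\xi^\top\beta$ if in addition $\|\xi\|_0\le k/2$.

For $k\ge\sqrt p$ the rate is therefore $k/n$. This raises the known lower bound by a factor of about $k/\sqrt p$ and lowers the known upper bound by a factor $\log p$. In particular, (1) is false without its restriction on $k$. The theorem also gives the whole transition around $k=\sqrt p$.

**Theorem 2.** Let $n\to\infty$ with $n^{1+\delta}\le p\le\exp(n^{1/10})$. Then each of $\mathcal L^*$ and $\mathcal R^*$ tends to zero if and only if $k\log(p)/n\to0$.

So consistency for one coefficient requires as much sparsity as consistency for the whole vector. From (1), this follows only when $p\ge n^{2+\delta}$. Theorem 2 also shows that the formula of Theorem 1 fails at $k\asymp n/\log p$ when $p\le n^2$. Hence some margin below $n/\log p$ is needed in Theorem 1.

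### Method and credit

Carpentier and Verzelen [4] test the hypothesis $\|\beta\|_0\le k_0$. For $k_0>\sqrt p$ and $\Sigma=I$, their key idea is that many small coefficients can be resolved collectively down to size $(n\log p)^{-1/2}$, and no further.

For their upper bound, they condition on the response, which makes the correlations exactly Gaussian, and apply a Fourier statistic as in [8]. For their lower bound, they use moment-matched priors as in [11] and exchange them one coordinate at a time. They also compare two hypotheses through a third one. We use all three devices. The paper [4] does not consider estimation of a coefficient.

Two further steps handle the unknown $\Sigma$.

* For the upper bound, we learn a bounded matrix that inverts $\Sigma$ on sparse vectors, without any sparsity of $\Sigma$ or $\Sigma^{-1}$ (Lemma 2).
* For the lower bound, we hide the sign of $\beta_1$ along a chain of latent factors. This resembles the use of high-order spectral moments in [10, 16]. We analyze the chain by information percolation [1, 14]. Moment matching then makes the coefficient vector $k$-sparse.

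### Conventions

Put
$$L=\log p,\qquad \ell=\log(e+p/k^2),\qquad \kappa=\frac{\delta}{4(1+\delta)}<\frac14 .$$
Then $n\le p^{1-4\kappa}$ and $L\le n^{1/10}$.

Throughout, $n$ is large and constants depend only on $M,\delta,\alpha$. The symbols $o(1)$ and $O_P$, and the phrase "w.h.p." (with probability $1-o(1)$), are uniform in $p$, $k$ and the parameter. The norm $\|\cdot\|$ is the Euclidean or operator norm. Notation introduced in Section 2 or Section 3 is local to that section.

## 2. The upper bound

Fix a unit vector $\xi$. Our estimator is equivariant under rescaling of $Y$, so we may assume $\sigma=1$. Split the data into six folds of size $m=\lfloor n/6\rfloor$. On any fold, write $\mathbf X,\mathbf Y$ for the design matrix and the response vector.

### 2.1 Three preliminary estimators

Let $\|E\|_{\rm sp}$ be the maximum of $u^\top Ev$ over unit vectors $u,v$ with at most $2k$ nonzero entries each.

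**Lemma 1.** Let $\hat\Sigma$ be the empirical second-moment matrix of $N\ge kL$ copies of $X$. If $\Omega$ is fixed and $\|\Omega\|\le M$, then $\|\Omega(\hat\Sigma-\Sigma)\|_{\rm sp}\le C\sqrt{kL/N}$ with probability at least $1-1/p$.

*Proof.* For fixed unit $u,v$, the variable $u^\top\Omega(\hat\Sigma-\Sigma)v$ is an average of $N$ independent centered variables with subexponential norm at most $C$. Take a $1/4$-net on each support of size $2k$. Bernstein's inequality and a union bound over at most $(9p)^{4k}$ pairs give the result. ∎

On fold 1, let $\hat\beta$ be the least-squares estimator over $k$-sparse vectors, and put $h=\beta-\hat\beta$. Then $\|h\|_0\le2k$, and optimality of $\hat\beta$ gives
$$\|\mathbf Xh\|^2\le2\|\mathbf X^\top\boldsymbol\varepsilon\|_\infty\sqrt{2k}\,\|h\|.$$
W.h.p., $\|\mathbf X^\top\boldsymbol\varepsilon\|_\infty\le C\sqrt{mL}$, and $\|\mathbf Xh\|^2\ge m\|h\|^2/(2M)$ by Lemma 1. Hence $\|h\|^2\le CkL/n$ w.h.p.

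**Lemma 2.** From fold 2 one can compute a matrix $B$ such that $\|B\|\le M$ and, w.h.p., $\|B\Sigma-I\|_{\rm sp}\le CL^{-3}$.

*Proof.* Use $T=\lceil L^3\rceil$ disjoint batches of size $\lfloor m/T\rfloor$, with empirical second-moment matrices $\hat\Sigma_t$. Start from $\Omega_1=0$ and set
$$S_t\in\operatorname*{argmin}_{S\in\mathcal U}\|\Omega_t(S-\hat\Sigma_t)\|_{\rm sp},\qquad \Omega_{t+1}=\Omega_t+\frac1M(I-\Omega_tS_t),\qquad B=\frac1T\sum_{t=1}^T\Omega_t .$$
Since $S_t\in\mathcal U$, we have $\|\Omega_{t+1}\|\le(1-M^{-2})\|\Omega_t\|+M^{-1}$. Thus $\|\Omega_t\|\le M$ for all $t$.

The matrix $\Omega_t$ is independent of batch $t$, and $\Sigma$ is feasible in the definition of $S_t$. By Lemma 1, with probability at least $1-T/p$ and for all $t$,
$$\|\Omega_t(S_t-\Sigma)\|_{\rm sp}\le2\|\Omega_t(\hat\Sigma_t-\Sigma)\|_{\rm sp}\le C\sqrt{kL^4/n}\le CL^{-3}.$$
The recursion telescopes to
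$$I-B\Sigma=\frac MT\,\Omega_{T+1}+\frac1T\sum_{t=1}^T\Omega_t(S_t-\Sigma),$$
which proves the claim. ∎

The usual debiasing direction has a small *empirical* residual. We need a small *population* residual, and obtain it from the exponentiated gradient method [9].

**Lemma 3.** From fold 3 one can compute $w$ such that $\mathbb E\|w\|^2\le C$ and $\mathbb E\|\xi-\Sigma w\|_\infty\le C\sqrt{L/n}$.

*Proof.* Let $X_1,\dots,X_m$ be the covariates of the fold. Let $\eta=\sqrt{L/m}$ and let $\rho>0$ be a small constant. Start from $G_0=0$ and define
$$\Phi_t=\sum_j\cosh(\eta G_{t,j}),\qquad w_{t,j}=\frac\rho\eta\,\frac{\sinh(\eta G_{t-1,j})}{\Phi_{t-1}},\qquad g_t=\xi-X_tX_t^\top w_t,\qquad G_t=G_{t-1}+g_t.$$
Output $w=m^{-1}\sum_{t=1}^m w_t$.

Write $\mathbb E_{t-1}$ for expectation given the past. Put $\bar g_t=\mathbb E_{t-1}g_t=\xi-\Sigma w_t$ and $V_t=1+\|w_t\|^2$. Given the past, $X_{t,j}X_t^\top w_t$ has subexponential norm at most $C\|w_t\|$. Also $\eta\|w_t\|\le\eta\|w_t\|_1\le\rho$. So there is $C_0=C_0(M)$ such that, for all small enough $\rho$,
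$$\mathbb E_{t-1}e^{\pm\eta(g_{t,j}-\bar g_{t,j})}\le e^{C_0\eta^2V_t},\qquad \mathbb E_{t-1}e^{\pm\eta g_{t,j}}\le1\pm\eta\bar g_{t,j}+C_0\eta^2V_t. \tag{2}$$

We have $w_t^\top\bar g_t\le M/2-\|w_t\|^2/(2M)$. Take $\rho\le1/(2M(C_0+1))$. The second bound in (2) gives
$$\mathbb E_{t-1}\frac{\Phi_t}{\Phi_{t-1}}\le1+\eta^2\big(\rho^{-1}w_t^\top\bar g_t+C_0V_t\big)\le1+\eta^2(C-\|w_t\|^2).$$
Since $\Phi_m\ge\Phi_0=p$, Jensen's inequality yields
$$L\le\mathbb E\log\Phi_m\le L+\eta^2\Big(Cm-\sum_t\mathbb E\|w_t\|^2\Big).$$
Therefore $\sum_t\mathbb E\|w_t\|^2\le Cm$, so $\mathbb E\|w\|^2\le C$. Moreover $\eta\,\mathbb E\|G_m\|_\infty\le\mathbb E\log(2\Phi_m)\le CL$.

Let $D=\sum_t(g_t-\bar g_t)$. The first bound in (2) gives $\mathbb E\exp(\eta\|D\|_\infty-C_0\eta^2\sum_tV_t)\le2p$. By Jensen's inequality, $\eta\,\mathbb E\|D\|_\infty\le CL$. Finally, $\xi-\Sigma w=(G_m-D)/m$. ∎

Put $a=\xi-\Sigma w$. With probability at least $1-\alpha/2$,
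$$\|h\|^2\le \frac{CkL}n,\qquad \|B\Sigma-I\|_{\rm sp}\le CL^{-3},\qquad \|w\|+\|a\|\le C,\qquad \|a\|_\infty\le C\sqrt{\frac Ln}. \tag{3}$$
From now on we condition on folds 1–3 and assume (3). It suffices to obtain an error that is $O_P(\Psi)$.

### 2.2 The estimator

On each later fold let $R=\mathbf Y-\mathbf X\hat\beta=\mathbf Xh+\boldsymbol\varepsilon$. On fold 6 compute
$$\hat\theta_0=\xi^\top\hat\beta+w^\top\mathbf X^\top R/m,\qquad \hat a=\xi-\mathbf X^\top\mathbf Xw/m .$$
The term $w^\top\mathbf X^\top R/m$ has mean $w^\top\Sigma h$ and variance $O(1/n)$. Hence
$$\xi^\top\beta-\hat\theta_0=a^\top h+O_P(n^{-1/2}),\qquad |a^\top h|\le\|a\|_\infty\sqrt{2k}\,\|h\|\le CkL/n. \tag{4}$$
This is the classical bound. It does not use $B$, and it holds whenever $kL/n\to0$.

If $k\le p^{1/2-\kappa}$, then $\ell\ge2\kappa L$ and $\hat\theta_0$ suffices. So assume $k>p^{1/2-\kappa}$. Then
$$np^{\kappa}\le k^2,\qquad k\ge p^{1/4}. \tag{5}$$
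We now estimate the bias $a^\top h$.

Put $\tau^2=1+h^\top\Sigma h$, $g=B\Sigma h$ and $\Gamma=B\Sigma B^\top-gg^\top/\tau^2$. Given $R$, the vectors $BX_i$ are independent with laws $N(gR_i/\tau^2,\Gamma)$, and $\|\Gamma\|\le M^3$. As in [4], it follows that
$$\frac{B\mathbf X^\top R}{\|R\|}\ \Big|\ R\ \sim\ N\Big(\frac{\|R\|}{\tau^2}\,g,\ \Gamma\Big). \tag{6}$$
Call this statistic $Z'$ on fold 4 and $Z$ on fold 5. Let $\lambda'$ and $\lambda$ be the corresponding values of $\|R\|/\tau^2$.

On fold 4 also compute
$$A=\sqrt m\,(\xi-\mathbf X^\top\mathbf Xw/m),\qquad \hat v_j=\min\Big\{M^3,\ \frac{\|\mathbf XB^\top e_j\|^2-(Z'_j)^2}{m-1}\Big\}.$$
For a small constant $b$ and a large constant $K$, define
$$J=\{j:|A_j|+|Z'_j|>K\sqrt\ell\},\qquad t_j=b\min(1+|A_j|,\sqrt L),\qquad \varphi_j(z)=z-e^{t_j^2\hat v_j/2}\,\frac{\sin(t_jz)}{t_j}.$$
With $R^{(5)}$ the residual vector of fold 5, the final estimator is
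$$\hat\theta=\hat\theta_0+\frac{\|R^{(5)}\|}{m}\,S,\qquad S=\sum_{j\in J}\hat a_j\varphi_j(Z_j).$$

The statistic $\varphi_j(Z_j)$ is nearly unbiased for $f_j(\lambda g_j)$, where $f_j(x)=x-\sin(t_jx)/t_j$. This function is close to the identity, but vanishes to third order at zero:
$$|f_j(x)-x|\le1/t_j,\qquad |f_j(x)|\le\min(2|x|,\ t_j^2|x|^3). \tag{7}$$

### 2.3 Analysis

We shall prove
$$\sqrt m\,(S-\lambda a^\top h)=O_P(k\ell). \tag{8}$$
We have $\|R^{(5)}\|=O_P(\sqrt n)$ and $\lambda\|R^{(5)}\|/m=1+O_P(n^{-1/2})$. So (4) and (8) give $\hat\theta-\xi^\top\beta=O_P(\Psi)$, as required.

The numerator in $\hat v_j$ has law $\Gamma_{jj}\chi^2_{m-1}$, and $\tau\to1$. Thus w.h.p.
$$\lambda,\lambda'\in[\sqrt m/2,\,2\sqrt m],\qquad \max_j|\hat v_j-\Gamma_{jj}|\le C\sqrt{L/n}.$$
The pointwise inequalities below are asserted on this event.

Put $\bar a=\sqrt m\,a$, $\mu=\lambda g$ and $\Delta=\mu-\lambda h$. By (3),
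$$\|\bar a\|_\infty\le C\sqrt L,\quad \|\bar a\|^2\le Cn,\quad \|\mu\|^2+\|\Delta\|^2\le CkL,\quad \max_{|I|\le2k}\|\Delta_I\|\le C\sqrt k\,L^{-5/2}. \tag{9}$$

Let $N_j=|A_j-\bar a_j|+|Z'_j-\lambda'g_j|$. By Bernstein's inequality and (6), there is $c_1>0$ such that
$$\mathbb EN_j^2\le C,\qquad \mathbb P(N_j>x)\le4e^{-c_1x^2}\quad(0\le x\le\sqrt m). \tag{10}$$
Choose $b$ with $M^3b^2\le\min(\kappa,c_1/8)$, and $K>3$ with $c_1(K-3)^2\ge2$. Put $q_j=e^{M^3t_j^2}$. Then $q_j\le p^\kappa$, $\varphi_j(0)=0$ and $|\varphi_j'|\le2\sqrt{q_j}$.

Let $\mathcal F$ be generated by folds 1–4 and $R^{(5)}$. Given $\mathcal F$, we have $Z\sim N(\mu,\Gamma)$. Write $\bar\varphi_j=\mathbb E[\varphi_j(Z_j)\mid\mathcal F]$. The left side of (8) is $T_1+T_2+T_3+T_4$, where
$$T_1=\sum_j\bar a_j\big(1_{j\in J}f_j(\mu_j)-\lambda h_j\big),\qquad T_2=\sum_{j\in J}\bar a_j\big(\bar\varphi_j-f_j(\mu_j)\big),$$
$$T_3=\sum_{j\in J}\bar a_j\big(\varphi_j(Z_j)-\bar\varphi_j\big),\qquad T_4=\sqrt m\sum_{j\in J}(\hat a_j-a_j)\varphi_j(Z_j).$$

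**The term $T_1$ off the support of $h$.** Here $\mu_j=\Delta_j$. Let $I$ index the $2k$ largest $|\Delta_j|$. By (9), $\sum_{j\in I}|\Delta_j|\le CkL^{-5/2}$, and $|\Delta_j|\le CL^{-5/2}$ for $j\notin I$. By (7), these coordinates contribute at most
$$C\sqrt L\,\big(kL^{-5/2}+L\cdot L^{-5/2}\|\Delta\|^2\big)\le Ck .$$

**The term $T_1$ on the support of $h$.** The $j$th summand is at most
$$|\bar a_j\Delta_j|+|\bar a_j|/t_j+|\bar a_j\mu_j|1_{j\notin J}$$
in absolute value. The first terms sum to at most $Ck$ by (9). Since $|\bar a_j|\le\min(|A_j|+N_j,\,C\sqrt L)$, the second term is at most $C(1+N_j)$. If $j\notin J$, then $|\bar a_j|\le K\sqrt\ell+N_j$ and $|\mu_j|\le4(K\sqrt\ell+N_j)$. The total is therefore at most
$$Ck+C\sum_{j:\,h_j\ne0}(\ell+N_j^2)=O_P(k\ell).$$

**The term $T_2$.** We have $\mathbb E[\sin(t_jZ_j)\mid\mathcal F]=e^{-t_j^2\Gamma_{jj}/2}\sin(t_j\mu_j)$. Hence
$$|\bar\varphi_j-f_j(\mu_j)|\le|\mu_j|\,\big|e^{t_j^2(\hat v_j-\Gamma_{jj})/2}-1\big|\le C|\mu_j|L^{3/2}/\sqrt n .$$
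By Cauchy–Schwarz, (9) and (5), $|T_2|\le C\sqrt k\,L^2\le Ck$.

**The term $T_3$.** The Gaussian Poincaré inequality gives
$$\mathbb E[T_3^2\mid\mathcal F]\le4\|\Gamma\|\sum_j\bar a_j^2q_j\le Cnp^\kappa\le Ck^2 .$$

**The term $T_4$.** Fold 6 is independent of the other folds. The vector $\sqrt m(\hat a-a)$ is centered, and its covariance has operator norm at most $2M^2\|w\|^2$. Therefore
$$\mathbb E[T_4^2\mid\mathcal F]\le C\sum_{j\in J}q_j(\mu_j^2+1)\le Cp^\kappa kL+C\sum_{j\in J}q_j .$$
The first term is at most $Ck^2$, by $kL\le n$ and (5).

At most $Cn$ indices have $|\bar a_j|>1$ or $\sqrt m|g_j|>1$. They contribute at most $Cnp^\kappa\le Ck^2$ to the last sum. For every other index,
$$q_j1_{j\in J}\le \exp\big(M^3b^2\min(2+N_j,\sqrt L)^2\big)\,1\{N_j>(K-3)\sqrt\ell\}.$$
By Cauchy–Schwarz, (10) and the choice of $b$ and $K$, the right side has expectation at most $Ce^{-\ell}\le Ck^2/p$. Thus $T_4=O_P(k)$.

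This proves (8), and with it the upper bound in Theorem 1.

## 3. The lower bounds

### 3.1 A reduction, and the case $k\le\sqrt p$

**Lemma 4.** For $\zeta=\pm1$, let $\Pi_\zeta$ be a prior under which, w.h.p., the parameter lies in $\Theta(k)$ and $\zeta\beta_1\ge\rho$. Let $P_\zeta$ be the resulting law of the data. If $\mathrm{TV}(P_+,P_-)\le1/2-\alpha$, then $\mathcal L^*\ge c\rho$.

*Proof.* Under $P_+$, a valid interval meets $[\rho,\infty)$ with probability at least $1-\alpha-o(1)$. It meets $(-\infty,-\rho]$ with probability at least $1-\alpha-\mathrm{TV}(P_+,P_-)-o(1)$. So, with probability at least $1/2-\alpha-o(1)$, the parameter is in $\Theta(k)$ and the length is at least $2\rho$. ∎

Taking $\Sigma=I$, $\sigma=1$ and $\beta=\pm c\,n^{-1/2}e_1$ gives $\mathcal L^*\ge cn^{-1/2}$ by Pinsker's inequality. This already settles $k=1$.

For the other bounds, write $X=(D,W)$ with $W\in\mathbb R^{p-1}$. Consider the Gaussian laws
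$$W=aD+\Lambda h\,Y+\Lambda^{1/2}G, \tag{11}$$
where $D,Y,G$ are independent and standard Gaussian, $a,h\in\mathbb R^{p-1}$ and $\Lambda\succ0$. The terms involving $Y$ in the log-density are
$$-\tfrac12(1+h^\top\Lambda h)Y^2+Yh^\top(W-aD).$$
So (11) is a regression model with
$$\sigma^2=\frac1{1+h^\top\Lambda h},\qquad \beta=\sigma^2(-a^\top h,\ h),\qquad \Sigma=\begin{pmatrix}1&a^\top\\ a&\Lambda+aa^\top+\Lambda hh^\top\Lambda\end{pmatrix}. \tag{12}$$
There is $c_M\in(0,1)$ such that $\max(\|a\|,\|h\|,\|\Lambda-I\|)\le c_M$ implies $\Sigma\in\mathcal U$ and $\sigma^2\in[1/2,1]$. We write $\mathbf D,\mathbf Y,\mathbf W_j\in\mathbb R^n$ for the columns of the data.

For $2\le k\le\sqrt p$ we use a prior of the type in [2]. Let $S$ be a uniformly random subset of $[p-1]$ of size $k-1$. Take $\Lambda=I$, $a=\sqrt{c_2\ell/n}\,1_S$ and $h=-\zeta a$, with $c_2\le1/3$. By (12), $\zeta\beta_1\ge ck\ell/n$.

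Condition on $\mathbf D,\mathbf Y$. W.h.p. $\|\mathbf D-\zeta\mathbf Y\|^2\le3n$. Let $S'$ be an independent copy of $S$. The $\chi^2$ divergence of the law of $\mathbf W$ from pure noise then satisfies
$$1+\chi^2\le\mathbb E e^{3c_2\ell|S\cap S'|}\le\exp\Big(\frac{k^2}p\big[(e+p/k^2)^{3c_2}-1\big]\Big)\le e^{3ec_2}.$$
The second step bounds the hypergeometric moment generating function by the binomial one [5, Theorem 4]. The third uses $y^t-1\le t(y-1)$ for $t\in[0,1]$, and $k^2\le p$. For small $c_2$, Lemma 4 gives $\mathcal L^*\ge ck\ell/n$.

It remains to prove $\mathcal L^*\ge ck/n$ for $k>\sqrt p$.

### 3.2 A chain of latent factors

Let $\lambda>0$ be a constant with $\max(8\lambda,\sqrt{2\lambda})\le c_M$. Put
$$r=1+\lceil1/\kappa\rceil,\qquad q=\Big\lfloor\frac{p-1}r\Big\rfloor,\qquad \vartheta^2=\frac{\kappa L}{2(r+2)^2n},\qquad \epsilon=\frac\lambda{q\vartheta^2}\le \frac{Cn}p .$$

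Fix disjoint blocks $\mathcal B_1,\dots,\mathcal B_r\subset[p-1]$ of size $q$. Independently for each $j$ in a block, let $x_j=\pm\vartheta$ with probability $\epsilon/2$ each, and $x_j=0$ otherwise. Outside the blocks let $x_j=0$. Call $j$ *active* if $x_j\ne0$. Let $x^{(i)}$ be the part of $x$ supported on $\mathcal B_i$, and let $\mathbf x$ be the matrix with columns $x^{(1)},\dots,x^{(r)}$.

Let $T=\sum_{i=1}^{r-1}(e_{i+1}-e_i)(e_{i+1}-e_i)^\top$ be the Laplacian of a path with $r$ vertices. For $\gamma\in(0,1]$ and $\zeta=\pm1$, define
$$a=x^{(1)},\qquad \Lambda=I+\mathbf xT\mathbf x^\top,\qquad v=-\zeta\gamma\Lambda^{-1}x^{(r)} .$$

The matrix $N=\mathbf x^\top\mathbf x$ is diagonal. Its diagonal entries have mean $\lambda$ and variance at most $\lambda\vartheta^2$, so $N\to\lambda I$ in probability. Since $\Lambda\mathbf x=\mathbf x(I+TN)$,
$$v=-\zeta\gamma\,\mathbf x(I+TN)^{-1}e_r,\qquad -\zeta a^\top v=\gamma N_{11}\big[(I+TN)^{-1}\big]_{1r}.$$
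The matrix $I+\lambda T$ is tridiagonal with off-diagonal entries $-\lambda$. By the cofactor formula,
$$c_*:=\lambda\big[(I+\lambda T)^{-1}\big]_{1r}=\frac{\lambda^r}{\det(I+\lambda T)}>0.$$
Consequently the following event $\mathcal E$, which depends only on $x$, holds w.h.p.:
$$\|N\|\le2\lambda,\qquad |v_j|\le2\gamma|x_j|\ \text{ for all }j,\qquad -\zeta a^\top v\ge c_*\gamma/2. \tag{13}$$
On $\mathcal E$ there are at most $2r\lambda/\vartheta^2$ active indices. Also $\|a\|$, $\|v\|$ and $\|\Lambda-I\|$ are at most $c_M$.

The next proposition says that the data do not reveal $\zeta$, even when noise is added on the active coordinates. It supplies our intermediate hypotheses.

**Proposition 5.** Let $\nu_0$ be any probability measure on $[-1,1]$. Given $x$, let $H_j/\vartheta\sim\nu_0$ independently for active $j$, and let $H_j=0$ otherwise. Let $Q_\zeta$ be the law of $n$ observations from
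$$W=aD+(H-\zeta\gamma x^{(r)})Y+\Lambda^{1/2}G,$$
averaged over $(x,H)$. Then $\mathrm{TV}(Q_+,Q_-)\to0$, uniformly in $\nu_0$ and $\gamma$.

*Proof.* Let $\zeta$ be a uniform random sign. By Pinsker's inequality it suffices to show that the mutual information $\mathsf I(\zeta;\text{data})$ tends to zero.

*Step 1: hidden signs.* Let $\phi_0=\mathbf D$ and $\phi_r=\gamma\mathbf Y$. Let $\phi_1,\dots,\phi_{r-1}$ be independent standard Gaussian vectors in $\mathbb R^n$. Attach a sign $\omega_{i,s}$ to each vertex of $\{0,\dots,r\}\times[n]$, as follows:

* in layer $0$, all signs equal $1$;
* in layer $r$, all signs equal $\zeta$;
* in the other layers, the signs are independent and uniform.

Put $F_{i,s}=\omega_{i,s}\phi_{i,s}$. Then $Q_\zeta$ is generated by
$$\mathbf W_j=x_j(F_{i-1}-F_i)+H_j\mathbf Y+G_j\qquad(j\in\mathcal B_i),$$
with independent $G_j\sim N(0,I_n)$. Columns outside the blocks are pure noise and can be ignored.

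The pair $(\phi,\mathbf Y)$ is independent of $\zeta$, so $\mathsf I(\zeta;\text{data})\le\mathsf I(\zeta;\mathbf W\mid\phi,\mathbf Y)$. Put
$$u_s=\vartheta^2\Big(|Y_s|+\sum_{i=0}^r|\phi_{i,s}|\Big)^2 .$$
By the choice of $\vartheta$, w.h.p.
$$\sum_su_s\le\kappa L,\qquad u_{\max}:=\max_su_s\le CL^2/n. \tag{14}$$
The information is always at most $\log2$, so we may fix $(\phi,\mathbf Y)$ satisfying (14). The columns are then independent given $\omega$. We view column $j$ as the output of a channel $K_j$, defined for every sign array $\omega$.

*Step 2: a more informative channel.* Put $\bar\epsilon=2\epsilon^2p^\kappa$, which is $o(1)$. Let $\mathcal P$ be the set of points of a Poisson process on $[n]$ with intensities $u_s$.

For $j\in\mathcal B_i$ define a channel $K'_j$ as follows. With probability $\bar\epsilon$, let $I_j$ be an independent copy of $\mathcal P$. Otherwise let $I_j=\emptyset$. The output is $I_j$, together with the restriction of $\omega$ to $\{i-1,i\}\times I_j$, *modulo a global sign*.

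We claim that, for all input laws $P,P'$,
$$\chi^2(PK_j\,\|\,P'K_j)\le\chi^2(PK'_j\,\|\,P'K'_j). \tag{15}$$

For $I\subset[n]$, consider the restriction of $\omega$ to $\{i-1,i\}\times I$ modulo sign. Let $\chi^2_I$ be the divergence between its laws under $P$ and $P'$. The right side of (15) equals $\bar\epsilon\,\mathbb E\chi^2_{\mathcal P}$.

Let $\mathcal N=N(0,I_n)$, and let $\mathcal D_z$ be the density of $N(z,I_n)$ with respect to $\mathcal N$. Put $z(\omega)=\vartheta(F_{i-1}-F_i)+H_j\mathbf Y$, so that $z_s(\omega)^2\le u_s$. The sign of $x_j$ is uniform and independent of $H_j$. Hence the output of $K_j$ has density
$$1-\epsilon+\epsilon\,\mathbb E_{H_j}\bar{\mathcal D}_\omega,\qquad \bar{\mathcal D}_\omega=\tfrac12\big(\mathcal D_{z(\omega)}+\mathcal D_{z(-\omega)}\big),$$
where $H_j/\vartheta\sim\nu_0$. This density is at least $1/2$. By Jensen's inequality, the left side of (15) is at most
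$$2\epsilon^2\,\mathbb E_{H_j}\big\|\mathbb E_P\bar{\mathcal D}_\omega-\mathbb E_{P'}\bar{\mathcal D}_\omega\big\|^2_{L^2(\mathcal N)}.$$

Fix $H_j$, and expand $\langle\mathcal D_z,\mathcal D_{z'}\rangle=e^{z^\top z'}$ in a power series. The squared norm equals
$$\sum_{d\ge0}\frac1{d!}\sum_{\mathbf s\in[n]^d}(\mathbb E_Pg_{\mathbf s}-\mathbb E_{P'}g_{\mathbf s})^2,\qquad g_{\mathbf s}(\omega)=\frac12\Big(\prod_{l=1}^dz_{s_l}(\omega)+\prod_{l=1}^dz_{s_l}(-\omega)\Big).$$
The function $g_{\mathbf s}$ depends only on the restriction of $\omega$ to $\{i-1,i\}\times\{s_1,\dots,s_d\}$ modulo sign. It satisfies $g_{\mathbf s}^2\le\prod_lu_{s_l}$. By Cauchy–Schwarz, the sum is at most
$$\sum_{d\ge0}\frac1{d!}\sum_{\mathbf s\in[n]^d}\Big(\prod_lu_{s_l}\Big)\chi^2_{\{s_1,\dots,s_d\}}=e^{\sum_su_s}\,\mathbb E\chi^2_{\mathcal P}\le p^\kappa\,\mathbb E\chi^2_{\mathcal P}.$$
This proves (15).

*Step 3: replacing the channels.* We follow the "less noisy" argument of [13, 14]. For probability measures $P,P'$ one has
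$$\mathrm{KL}(P\|P')=\int_0^1\chi^2\big(P\,\|\,(1-t)P+tP'\big)\frac{dt}t .$$
Apply this to the output laws. Since channels preserve mixtures, (15) gives the same inequality for Kullback–Leibler divergences. Mutual information is an average of such divergences. Thus, for *every* joint law of $(\zeta,\omega)$, the output of $K'_j$ carries at least as much information about $\zeta$ as the output of $K_j$.

Let $O_j$ be the $j$th output, and let $O_{-j}$ be all the others. We have
$$\mathsf I(\zeta;O_j,O_{-j})=\mathsf I(\zeta;O_{-j})+\mathsf I(\zeta;O_j\mid O_{-j}).$$
Conditioning on $O_{-j}$ changes the law of $(\zeta,\omega)$, but not the $j$th channel. So we may replace each $K_j$ by $K'_j$, one at a time, without decreasing the information.

*Step 4: percolation.* The sets $I_j$ are independent of each other and of $\omega$. Form the hypergraph with edges $\{i-1,i\}\times I_j$, for $j\in\mathcal B_i$.

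Suppose no connected component meets both layer $0$ and layer $r$. Flip all signs in the components that meet layer $r$. This preserves the law of $\omega$ and every output, and it flips $\zeta$. So in this case the outputs carry no information about $\zeta$.

Otherwise, some path of distinct edges joins the two layers, and it has at least $r$ edges. Hence there are distinct $j_1,\dots,j_r$ and points $s_l\in I_{j_l}\cap I_{j_{l+1}}$ for $l<r$. By (14),
$$\mathbb P(s\in I_j)\le\bar\epsilon u_s,\qquad \sum_{s'}\mathbb P(s,s'\in I_j)\le\bar\epsilon u_s\Big(1+\sum_{s'}u_{s'}\Big)\le\bar\epsilon u_{\max}L .$$
Summing over the $s_l$ and the $j_l$, the probability of such a path is at most
$$p\bar\epsilon L\,(p\bar\epsilon u_{\max}L)^{r-1}.$$
Since $\bar\epsilon\le Cn^2p^{\kappa-2}$ and $n\le p^{1-4\kappa}$, we have $\bar\epsilon L\le1$ and
$$p\bar\epsilon u_{\max}L\le CL^3np^{\kappa-1}\le p^{-2\kappa}.$$
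As $r-1\ge1/\kappa$, the probability is at most $1/p$. The conditional information is therefore at most $(\log2)/p$. ∎

**Proof of Theorem 2.** If $kL/n\to0$, use (4). Otherwise pass to a subsequence on which $k\ge c_0n/L$ for some $c_0>0$. Choose the constant $\lambda$, now depending also on $c_0$, so small that $2r\lambda/\vartheta^2\le k-1$.

Take $\gamma=1$ and $h=v$ in (11). By (12) and (13), w.h.p. the parameter lies in $\Theta(k)$ and $\zeta\beta_1\ge c_*/4$. The law of the data is $Q_\zeta$ with $\nu_0=\delta_0$. Proposition 5 and Lemma 4 show that $\mathcal L^*$ stays bounded away from zero along the subsequence. ∎

### 3.3 Replacing a small shift by a rare jump

The support of $v$ has size of order $n/L$, which is too large for Theorem 1. We reduce it by moment matching.

**Lemma 6.** Let $J\ge1$ be an integer and let $\pi\in(0,1]$. There is a symmetric probability measure $\nu_0$ on $[-1,1]$, with $\nu_0(\{0\})\ge1-\pi$, that has the following property. For every $|y|\le\pi/(16J)$ there is a probability measure $\nu_y$ on $[-2,2]$, with $\nu_y(\{0\})\ge1-\pi$, whose first $J$ moments equal those of $\nu_0$ translated by $y$.

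*Proof.* Let $f(z)=\sum_{d=0}^J f_dz^d$ be a real polynomial with $|f|\le1$ on $[-1,1]$. Bernstein's classical growth inequality gives, for complex $z$,
$$|f(z)|\le\big(|z|+\sqrt{1+|z|^2}\big)^J\le e^{J|z|}.$$
Cauchy's estimate on the circle $|z|=2/J$ yields $|f_d|\le8(J/2)^d$. By the Hahn–Banach and Riesz theorems, there are signed measures $s_1,\dots,s_J$ on $[-1,1]$, each of total variation at most one, such that
$$f_d=8(J/2)^d\int f\,ds_d$$
for all polynomials $f$ of degree at most $J$.

The measure $\sum_d2^{-d}|s_d|$ has mass at most one. So there is a symmetric probability measure $\nu$ on $[-1,1]$ with $2\nu\ge\sum_d2^{-d}|s_d|$. Put
$$\nu_0=(1-\pi)\delta_0+\pi\nu,\qquad s^y=8\sum_{d=1}^J(-yJ/2)^ds_d .$$
Then $\int f\,ds^y=f(-y)-f(0)$ whenever $\deg f\le J$. Also $|s^y|\le16J|y|\,\nu\le\pi\nu$. Hence
$$(1-\pi)\delta_{-y}+\big[\pi\nu-(1-\pi)s^y\big]$$
is a sum of two nonnegative measures. It has the same moments as $\nu_0$ in degrees $0,\dots,J$. Its translate by $y$ is the required $\nu_y$. ∎

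### 3.4 The lower bound for $\sqrt p<k\le n/L^{10}$

Set
$$J=\lceil8L\rceil,\qquad \pi=\frac{k\vartheta^2}{4r\lambda}\asymp\frac{kL}n,\qquad \gamma=\frac\pi{32J}\asymp\frac kn .$$
Take $\nu_0$ and $\nu_y$ from Lemma 6.

**The priors.** Draw $x$, and form $a,\Lambda,v$ as in Section 3.2. On $\mathcal E$, (13) gives $|v_j|/\vartheta\le\pi/(16J)$. So we can draw
$$h_j/\vartheta\sim\nu_{v_j/\vartheta}$$
independently for the active $j$. Put $h_j=0$ for inactive $j$, and put $h=0$ off $\mathcal E$. Through (11) this defines a prior $\Pi_\zeta$ and a law $P_\zeta$ of the data.

Fix $x\in\mathcal E$. The number of active indices times $\pi$ is at most $k/2$. By Chebyshev's inequality, $\|h\|_0\le k-1$ w.h.p., and then $\|h\|^2\le4k\vartheta^2=o(1)$. So the parameter lies in $\Theta(k)$ w.h.p.

First moments match and $\nu_0$ is symmetric, so $\mathbb E[h\mid x]=v$. Moreover
$$\operatorname{Var}(a^\top h\mid x)\le2k\vartheta^4\le CkL^2/n^2=o(\gamma^2),$$
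because $k>\sqrt p$. By (12) and (13), w.h.p.
$$\zeta\beta_1\ge c_*\gamma/8\ge ck/n. \tag{16}$$

**Exchanging one coordinate at a time.** Let $H$ be as in Proposition 5, with the present $\nu_0$. Let $P'_\zeta$ be the law of the data when $h$ is replaced by $v+H$. We compare $P_\zeta$ with $P'_\zeta$ as in [4].

Condition on $x\in\mathcal E$, on $\mathbf D$, and on $\mathbf Y$ with $\|\mathbf Y\|^2\le2n$. Change the law of one coordinate $h_j$ at a time, conditioning on all the other coordinates.

After multiplying $\mathbf W$ on the right by $\Lambda^{-1/2}$, the noise is standard Gaussian. The coordinate $h_j$ enters only through the mean shift $h_j\mathbf Y(\Lambda^{1/2}e_j)^\top$. Under either law of $h_j$, its squared Frobenius norm is at most $4\vartheta^2\cdot2n\cdot2\le L$.

Each exchange therefore compares two one-dimensional mixtures $\mathbb E\,N(U,1)$ and $\mathbb E\,N(U',1)$. Here $|U|,|U'|\le\sqrt L$, and the first $J$ moments of $U$ and $U'$ agree. Bound the $L^1$ distance by the $L^2$ distance between the densities relative to $N(0,1)$, and expand as in Step 2 above. This gives
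$$\mathrm{TV}^2\le\frac14\sum_{d>J}\frac{(\mathbb EU^d-\mathbb EU'^d)^2}{d!}\le\sum_{d>J}\Big(\frac{eL}d\Big)^d\le e^{-J}\le p^{-8}.$$
Summing over the coordinates and accounting for the excluded events, $\mathrm{TV}(P_\zeta,P'_\zeta)\le p^{-3}+o(1)$.

**Passing to $Q_\zeta$.** Under $P'_\zeta$, the coefficient of $Y$ in (11) is
$$\Lambda(v+H)=H-\zeta\gamma x^{(r)}+\mathbf xT\mathbf x^\top H .$$
It differs from the coefficient under $Q_\zeta$ only by the last term. Given $x\in\mathcal E$ and $H$, the Kullback–Leibler divergence between the two laws is
$$\tfrac n2\|\Lambda^{-1/2}\mathbf xT\mathbf x^\top H\|^2\le Cn\|\mathbf x^\top H\|^2.$$
Given $x$, the $H_j$ are independent and centered, so $\mathbb E[\|\mathbf x^\top H\|^2\mid x]\le k\vartheta^4/2$. The expected divergence is thus at most $CkL^2/n=o(1)$. By convexity and Pinsker's inequality, $\mathrm{TV}(P'_\zeta,Q_\zeta)=o(1)$.

Together with Proposition 5, these bounds give $\mathrm{TV}(P_+,P_-)=o(1)$. Lemma 4 and (16) now yield $\mathcal L^*\ge ck/n$. Since $\ell\le\log(e+1)$ in this range, Theorem 1 is proved for $\beta_1$.

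### 3.5 Other loadings

Let $\|\xi\|=1$ and $\|\xi\|_0\le k/2$. Relabel the coordinates so that $\xi_1\ne0$. Take an orthogonal matrix $O$ that acts only on the support of $\xi$ and satisfies $Oe_1=\xi$.

The map $X\mapsto OX$ sends $(\beta,\Sigma,\sigma)\in\Theta(\lceil k/2\rceil)$ to $(O\beta,O\Sigma O^\top,\sigma)\in\Theta(k)$, and $\xi^\top O\beta=\beta_1$. Replacing $k$ by $\lceil k/2\rceil$ reduces $\Psi$ by at most a factor two. The lower bound therefore transfers to $\xi^\top\beta$. This completes the proof of Theorem 1. ∎

## 4. What remains open

Theorem 1 does not give the exact rate for $n/\log^{10}p<k\ll n/\log p$, and we have not optimized the exponent 10. It also leaves out $p=n^{1+o(1)}$. Some condition on $p/n$ is needed, since least squares attains $n^{-1/2}$ for every $k$ when $p\le n/2$.

Our estimator uses $k$ and $M$, and it searches over sparse supports. We do not know whether a polynomial-time estimator attains $k/n$.
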